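\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Diag}{{\rm Diag}}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\dv}{{\rm div}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Entropy Rigidity and Barycenters \\ for Octonionic Positive Definite Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article proves the entropy rigidity conjecture for closed manifolds covered by $E_{6(-26)}/F_4$, the space of $3\times3$ octonionic positive definite (PD) matrices of determinant one. This symmetric space is irreducible and has rank two. The symmetric metric is shown to be the unique minimizer, up to homothety, of the normalized volume entropy among all Riemannian metrics, and the sharp inequality is obtained for maps of any degree. The spherical volume of these manifolds is also computed. The usual Jacobian bound for the barycenter map is too large on this space. It is repaired by adding the divergence of an explicit vector field built from the Jordan product. An example shows the effect of the correction.
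\end{abstract}

%========================================================================
\section{Introduction}

The volume entropy $h(g)$ of a closed Riemannian $n$-manifold is the exponential growth rate of the volume of balls in its universal cover. On a surface of genus at least two, the scale invariant quantity $h(g)^2\Vol(g)$ is smallest for metrics of constant curvature \citep{Katok}. The entropy rigidity conjecture of Gromov, Katok and Besson--Courtois--Gallot predicts the analogous property for every closed locally symmetric manifold $(M,g_0)$ of noncompact type. For irreducible spaces of dimension at least three, it says that any continuous map $f:(N,g)\to(M,g_0)$ of closed oriented $n$-manifolds satisfies
\begin{equation}
\label{eq:conj}
h(g)^n\,\Vol(N,g)\ \ge\ |\deg f|\;h(g_0)^n\,\Vol(M,g_0),
\end{equation}
and that for nonzero degree, equality holds only if $f$ is homotopic to a homothetic covering \citep[Question 5]{BCG96}; see also \citet[Conjecture 1]{CFsurvey}.

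The goal of this paper is to prove the conjecture, including its equality case, when $M$ is covered by the exceptional space $X=E_{6(-26)}/F_4$. This space has dimension 26 and rank two, and it has compact quotients by \citet{Borel}. We know of no irreducible space of rank greater than one for which \eqref{eq:conj} has been established in the literature.

The proof has two ingredients. The first is the barycenter map, introduced by \citet{DE}, developed by \citet{BCG95} and extended to higher rank by \citet{CFdegree}. Its Jacobian is controlled by the ratio $(\det H)^{1/2}/\det K$, where $H$ is a covariance and $K$ is an averaged Hessian. In rank one, $K$ is a function of $H$, and in dimension at least three the ratio is at most one. On $X$, the matrix $K$ depends on a second covariance $Q$, and the ratio can exceed one. The second ingredient is a vector field along the barycenter map whose divergence contains a negative sum of squares involving $Q$. Adding this divergence to the Jacobian preserves its integral and restores the sharp pointwise bound.

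The conjecture was proved in rank one by \citet{BCG95}, with a gap in the Cayley case filled by \citet{Ruan}. It was proved for products of rank one spaces without hyperbolic plane factors by \citet{CFproducts}; see also \citet{BCG07}. \citet{Merlin} proved the minimality of the symmetric metric for products of hyperbolic planes. For irreducible spaces of higher rank, minimality is known within the conformal class of $g_0$ \citep{BCG91}, and Jacobian bounds with a non-sharp constant were given by \citet{CFdegree}. The computation of the spherical volume in higher rank, which is settled here for $X$, is posed by \citet{Song} as a step towards the conjecture.

The correction has two precedents. \citet{BI} modified a projection at second order to make it area non-increasing, in their study of almost flat metrics. Integration by parts against a parallel tensor underlies the vanishing theorem of \citet{Matsushima}. In contrast to a perturbation argument, the estimate here must hold for all boundary measures, including nearly degenerate ones.

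Section \ref{sec:bary} describes the space $X$ and the barycenter map. Section \ref{sec:corr} introduces the correction and states the main results. Section \ref{sec:example} gives the example and Section \ref{sec:disc} discusses the scope of the method. Algebraic facts are collected in Appendix \ref{sec:aux}, and Appendix \ref{sec:proofs} contains the proofs.

%========================================================================
\section{The barycenter map for octonionic PD matrices}
\label{sec:bary}

\subsection{The space and its boundary}

Let $X$ be the set of PD elements of determinant one in the Jordan algebra of $3\times3$ Hermitian octonionic matrices, with product $Y\circ Z=(YZ+ZY)/2$ \citep{FK}. The group $G=E_{6(-26)}$ acts transitively on $X$, with stabilizer $F_4$. The tangent space at the identity consists of the traceless matrices. On it we define
\[
\langle Y,Z\rangle=\tfrac18\tr(Y\circ Z),\qquad
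Y*Z=\tfrac{\sqrt3}{2}\big(Y\circ Z-\tfrac13\tr(Y\circ Z)I\big),\qquad L_YZ=Y*Z .
\]
Both structures are $F_4$-invariant, so they extend to a metric $g_0$ and a parallel product on $TX$. The form $\langle Y*Z,Z'\rangle$ is totally symmetric. With this normalization, $h(g_0)=32$. For operators on a tangent space, $|T|$ denotes the Frobenius norm and $\|T\|$ the operator norm.

Let $\partial_FX$ be the $G$-orbit of the point at infinity in the direction $u_0=\Diag(2,0,-2)$. This orbit is the Furstenberg boundary. For $\theta\in\partial_FX$ with Busemann function $B_\theta$, put
\[
u=\nabla B_\theta,\qquad w=u*u,\qquad A=\nabla^2B_\theta .
\]
The vectors $u,w$ are orthonormal, $u*w=u$, $w*w=-w$, and
\begin{equation}
\label{eq:A}
A=\tfrac43I+\tfrac23L_w-2uu^\top-\tfrac23ww^\top
\end{equation}
(see Appendix \ref{sec:aux}). The eigenvalues of $A$ are $0,1,2$, with multiplicities $2,16,8$.

\subsection{Moments of a boundary measure}

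Given a probability measure $\mu$ on $\partial_FX$ and a point $x\in X$, define on $T_xX$
\[
H=26\!\int uu^\top d\mu,\quad K=\tfrac{13}{16}\!\int A\,d\mu,\quad Q=\int ww^\top d\mu,\quad S=\int uw^\top d\mu,\quad \bar w=\int w\,d\mu .
\]
Then $\tr H=\tr K=26$ and $0\le K\le\frac{13}{8}I$. Every symmetric operator decomposes orthogonally as $T=(\tr T/26)I+T^L+T^\circ$, where $T^L$ is its projection on the space of operators $L_Y$. Since $\tr(L_YL_Z)=14\langle Y,Z\rangle$, we have $H^L=\frac{13}{7}L_{\bar w}$ and $Q^L=-\frac1{14}L_{\bar w}$. Thus \eqref{eq:A} gives
\begin{equation}
\label{eq:K}
K-I=\tfrac14H^L-\tfrac1{16}H^\circ-\tfrac{13}{24}Q^\circ,\qquad K^L=\tfrac{13}{28}L_{\bar w}.
\end{equation}
We write throughout
\[
q=|Q^\circ|,\qquad \zeta=|S|,\qquad \omega=|\bar w|,\qquad \delta=|H-I|^2+q^2 .
\]

\subsection{The barycenter map and its differential}

Let $(M,g_0)$ be a closed oriented manifold covered by $X$, and let $(N,g)$ be a closed oriented Riemannian 26-manifold. All manifolds are connected. Let $f:N\to M$ be continuous, with lift $\tilde f:\tilde N\to X$.

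Call a $C^1$ map $y\mapsto\Phi_y$ from $\tilde N$ to the unit sphere of $L^2(\tilde N)$ \emph{equivariant} if $\Phi_{\gamma y}(\gamma z)=\Phi_y(z)$ for all $\gamma\in\pi_1N$. Denote by $g_\Phi$ the pullback of the Hilbert metric, written as a matrix in a $g$-orthonormal frame $e_1,\dots,e_{26}$. Let $\nu_x$ be the probability measure on $\partial_FX$ invariant under the stabilizer of $x$, and set
\[
\mu_y=\int_{\tilde N}\Phi_y(z)^2\,\nu_{\tilde f(z)}\,dz .
\]
Define the row vector of scores $\psi=(\psi_i)$ by $\partial_{e_i}\mu_y=\psi_i\mu_y$, and put
\[
\Psi=\tfrac{\sqrt{26}}{32}\,\psi,\qquad \Gamma=\int\Psi^\top\Psi\,d\mu_y .
\]

\begin{prop}
\label{prop:bary}
We have $\Gamma\le\frac{13}{128}g_\Phi$. The function $x\mapsto\int B_\theta(x)\,d\mu_y(\theta)$ has a unique critical point $F(y)$, at which $H$ and $K$ are PD. The map $F$ is $C^1$ and descends to a map $N\to M$ homotopic to $f$. Its differential is
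\begin{equation}
\label{eq:dF}
dF=-K^{-1}H^{1/2}\int\xi\,\Psi\,d\mu_y,\qquad \xi=\sqrt{26}\,H^{-1/2}u .
\end{equation}
\end{prop}

This is the construction of \citet{BCG95} and \citet{CFdegree}; a short proof is included in Appendix \ref{sec:proofs}. The components of $\xi$ are orthonormal in $L^2(\mu_y)$, so
\begin{equation}
\label{eq:naive}
|\Jac F|\le\frac{(\det H)^{1/2}}{\det K}\,(\det\Gamma)^{1/2}.
\end{equation}
The conjectured inequality would follow if the first factor were at most one. By \eqref{eq:K}, this fails whenever $H=I$ and $Q^\circ\ne0$.

%========================================================================
\section{The corrected Jacobian and entropy rigidity}
\label{sec:corr}

\subsection{A vector field attached to two boundary points}

For $\theta,\theta'\in\partial_FX$, with associated vector fields $u,w$ and $u',w'$, define
\[
W(\theta,\theta')=\langle w,w'\rangle\,\big(u*w'+\tfrac12u\big).
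\]
This field is unchanged when $*$ is replaced by $-*$. It is therefore equivariant under the full isometry group of $X$.

\begin{prop}
\label{prop:div}
With $a=\langle u,u'\rangle$ and $b=\langle w,w'\rangle$,
\[
\dv W-32\langle W,u+u'\rangle=1+b-26b^2-24ab .
\]
The integral of this function against $\mu\otimes\mu$ equals $-26q^2-24\zeta^2-\frac67\omega^2$.
\end{prop}

The term $-26q^2$ is what compensates for the presence of $Q^\circ$ in \eqref{eq:K}.

\subsection{A bound for the corrected Jacobian}

Define a vector field along $F$ and a function on $N$ by
\[
V(y)=\tfrac{3}{208}\iint W(\theta,\theta')\big|_{F(y)}\,d\mu_y\,d\mu_y,\qquad
J=\det(dF)+\frac{d}{dt}\Big|_{t=0}\det(dF+t\nabla V).
\]
The maps $F_t=\exp_F(tV)$ are $C^1$ and homotopic to $f$, so $\int_N\Jac F_t$ does not depend on $t$. The derivative of $\Jac F_t$ at $t=0$ is the second term of $J$. Hence
\begin{equation}
\label{eq:degree}
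\int_NJ=\deg f\cdot\Vol(M,g_0).
\end{equation}

To state a bound for $J$, suppose that $H$ is PD and put
\begin{align*}
\mathcal G&=\tfrac38q^2+\tfrac9{26}\zeta^2+\tfrac9{728}\omega^2,\qquad \chi=|(K-H)H^{-1/2}|,\\
v_0&=u*\big((Q-|Q|^2I)w\big)+\tfrac12\langle w,\bar w\rangle u+(L_w+\tfrac12I)Sw,\qquad
\beta^2=\tfrac{18}{2197}\int|v_0|^2d\mu .
\end{align*}
Define $\Theta\ge0$ by
\begin{equation}
\label{eq:Theta}
\Theta^2=\frac{\det H}{(\det K)^2}\,\Big((1-\mathcal G)^2+20\beta^2\Big)\Big(1+\frac{\chi^2}{20}\Big).
\end{equation}

\begin{thm}
\label{thm:J}
At every $y$, $|J|\le\Theta\,(\det\Gamma)^{1/2}$, where $\Theta$ is evaluated for $\mu_y$ at $F(y)$.
\end{thm}

\begin{thm}
\label{thm:Theta}
For every probability measure on $\partial_FX$ and every point of $X$ at which $H$ is PD,
\[
\Theta\le\exp\big(-\min(\delta,1)/1000\big)\le1 .
\]
\end{thm}

\subsection{Entropy rigidity and spherical volume}

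The main result follows from these two theorems and \eqref{eq:degree}.

\begin{thm}
\label{thm:main}
Let $(M,g_0)$ be a closed oriented manifold covered by $E_{6(-26)}/F_4$, let $(N,g)$ be a closed oriented Riemannian 26-manifold, and let $f:N\to M$ be continuous and of nonzero degree. Then
\[
h(g)^{26}\,\Vol(N,g)\ \ge\ |\deg f|\;h(g_0)^{26}\,\Vol(M,g_0).
\]
Equality holds if and only if $f$ is homotopic to a map that is a Riemannian covering after $g$ is multiplied by a constant.
\end{thm}

No curvature assumption is made on $g$. When $f$ is the identity, the theorem says that the normalized entropy determines $g_0$ among all metrics on $M$, up to scale and diffeomorphism.

The spherical volume of \citet{BCG91} is the infimum of $\int_M(\det g_\Phi)^{1/2}$ over equivariant maps $\Phi$, taken here to be $C^1$.

\begin{cor}
\label{cor:sph}
The spherical volume of $M$ equals
\[
\Big(\frac{h(g_0)^2}{4\cdot26}\Big)^{13}\Vol(M,g_0)=\Big(\frac{128}{13}\Big)^{13}\Vol(M,g_0).
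\]
\end{cor}

%========================================================================
\section{An example}
\label{sec:example}

Work at the identity, and identify a boundary point with its vector $u$. Choose one of the three $2\times2$ principal blocks uniformly at random. With probability $1/13$, let $u$ be a diagonal traceless unit matrix in that block, with a random sign. Otherwise, let $u$ be uniform among the off-diagonal unit matrices in the block.

For the resulting measure, $\int u\,d\mu=\bar w=0$, $S=0$ and $H=I$. The vector $w$ takes only three values, and $Q$ is half the projection on the diagonal matrices. By \eqref{eq:K}, $K$ has eigenvalue $3/4$ twice and $49/48$ twenty-four times. Therefore
\[
\frac{(\det H)^{1/2}}{\det K}=\frac{16}{9}\Big(\frac{48}{49}\Big)^{24}\approx1.084 .
\]
This measure is a weak limit of mixtures of the $\nu_x$ with the same barycenter, so the first factor in \eqref{eq:naive} also exceeds one for such mixtures. In contrast, here $v_0=0$ and $1-\mathcal G=43/52$, which gives $\Theta\approx0.90$.

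%========================================================================
\section{Discussion}
\label{sec:disc}

\subsection{The role of the lattice}

The argument does not use arithmeticity, superrigidity or a spectral gap for $M$. The fundamental group enters only through the equivariance of $\tilde f$ and the degree formula \eqref{eq:degree}. The gain over \eqref{eq:naive} comes from the pointwise identity in Proposition \ref{prop:div}.

\subsection{Other symmetric spaces}

This paper does not prove the conjecture for all symmetric spaces. The field $W$ can also be defined for real, complex and quaternionic $3\times3$ PD matrices. However, the proof of Theorem \ref{thm:Theta} uses the fact that the roots of $X$ have multiplicity 8, and we have not obtained the corresponding inequality for multiplicities 1, 2 and 4.

%========================================================================
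\appendix

\section{Auxiliary definitions and results}
\label{sec:aux}

\subsection{The product $*$}

We use the following standard facts \citep{FK,Helgason}. The group $F_4$ acts irreducibly on the tangent space at the identity, and every tangent vector is $F_4$-conjugate to a diagonal one. The tangent space is the orthogonal sum of the diagonal plane $\mathfrak a$ and three off-diagonal spaces $V_{ij}$ of dimension 8. For $Y=\Diag(y_1,y_2,y_3)$, Jordan multiplication by $Y$ acts on $V_{ij}$ as $(y_i+y_j)/2$, and the Jacobi operator of $Y$ acts as $-(y_i-y_j)^2/4$. The Hessian of a Busemann function is the nonnegative square root of minus the Jacobi operator of its gradient. The isometry group of $X$ is generated by $G$ and matrix inversion. Inversion preserves $\partial_FX$ and changes the sign of $*$.

At any point of $X$, the group $G$ carries $u$ to $u_0$ and $w$ to $w_0=u_0*u_0=\frac{2}{\sqrt3}\Diag(1,-2,1)$. The pair $u_0,w_0$ is an orthonormal basis of $\mathfrak a$, and the operators act as follows.
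\[
\begin{array}{c|ccccc}
 & u & w & V_{12} & V_{23} & V_{13}\\ \hline
L_u & u\mapsto w & w\mapsto u & \sqrt3/2 & -\sqrt3/2 & 0\\
L_w & 1 & -1 & -1/2 & -1/2 & 1\\
A & 0 & 0 & 1 & 1 & 2
\end{array}
\]
The table proves \eqref{eq:A}. It also shows that, for $Y=\cos t\,w_0+\sin t\,u_0$, the vector $Y*Y$ has unit length and $L_Y$ is a reflection on $\mathfrak a$. On the three spaces $V_{ij}$, the eigenvalues of $L_Y$ are $\cos t$ and $\cos(t\pm2\pi/3)$. This cubic structure goes back to \citet{Cartan}. Consequently, for all $Y$ and $Z$,
\[
\tr L_Y=0,\qquad \tr(L_YL_Z)=14\langle Y,Z\rangle,\qquad \|L_Y\|=|Y|,
\]
and $-|Y|$ is an eigenvalue of $L_Y$.

Since $*$ is parallel, $D=\nabla w$ is equal to $2L_uA$. The table gives
\begin{equation}
\label{eq:D}
\begin{gathered}
D=2L_u-2(uw^\top+wu^\top),\qquad Du=0,\qquad (L_w+\tfrac12I)D=0,\\
DL_u=I-L_w-2ww^\top\ge0 .
\end{gathered}
\end{equation}
Integrating the last inequality gives $\|Q\|\le r$, where $r=(1+\omega)/2\le1$. Also $q^2\le|Q|^2\le\|Q\|$, and $\zeta^2\le\|Q\|\int|u|^2d\mu$ by Cauchy--Schwarz. Hence
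\begin{equation}
\label{eq:r}
q^2\le r,\qquad\zeta^2\le r .
\end{equation}

\subsection{A lower bound for $K$}

For a unit vector $Y$, let $R_Y=I+L_{Y*Y}-2YY^\top$. Then $\langle R_uY,Y\rangle=\langle R_Yu,u\rangle$. If $Y\in\mathfrak a$, the reflection $L_{Y*Y}|_{\mathfrak a}$ fixes $Y$, so $R_Y$ vanishes on $\mathfrak a$. Its other eigenvalues have the form $1+\cos(t+2\pi j/3)$, each with multiplicity 8. Thus for every unit $Y$,
\[
0\le R_Y\le2I,\qquad \tr R_Y=24,\qquad |R_Y|^2=36 .
\]
By \eqref{eq:A} and \eqref{eq:D}, $A\ge R_u$.

Define $\ell$ so that $\frac{12}{13}\ell$ is the smallest eigenvalue of $\int R_u\,d\mu=I+L_{\bar w}-H/13$. Comparing with the trace, with $A$ and with $I+L_{\bar w}$ gives, respectively,
\begin{equation}
\label{eq:ell}
\ell\le1,\qquad K\ge\tfrac34\ell\,I,\qquad \omega\le1-\tfrac{12}{13}\ell .
\end{equation}
Let $Y$ be a unit eigenvector for this smallest eigenvalue. Let $Z_i$ be orthonormal eigenvectors of $H$ with eigenvalues $\lambda_i$, and put $p_i=\langle R_YZ_i,Z_i\rangle/24$. Then
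\begin{equation}
\label{eq:p}
\ell=\sum p_i\lambda_i,\qquad 0\le p_i\le\tfrac1{12},\qquad\sum p_i=1,\qquad\sum p_i^2\le\tfrac1{16}.
\end{equation}
In particular, $K$ is PD whenever $H$ is.

%========================================================================
\section{Proofs}
\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:bary}}

The measures $\nu_x$ have positive continuous densities with respect to each other. So $\mu_y$ has full support, and it is $C^1$ in total variation as a function of $y$. Applying Cauchy--Schwarz to the integral over $z$, for each fixed $\theta$, gives $\int\psi^\top\psi\,d\mu_y\le4g_\Phi$. This is the bound on $\Gamma$.

Full support and irreducibility imply that $H$ is PD at every point, and hence so is $K$. The function $\int B_\theta\,d\mu_y$ is therefore strictly convex. In particular, $\int B_\theta\,d\nu_z$ is strictly convex, and by symmetry it is minimal at $z$. It thus has positive asymptotic slope along every geodesic ray. These functions are 1-Lipschitz, so their mixture $\int B_\theta\,d\mu_y$ has the same property and attains its minimum.

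The implicit function theorem, applied to $\int u\,d\mu_y=0$, shows that $F$ is $C^1$ and that
\begin{equation}
\label{eq:implicit}
\tfrac{16}{13}K\,dF+\int u\,\psi\,d\mu_y=0 .
\end{equation}
This is \eqref{eq:dF}. The map $F$ is equivariant, and geodesic interpolation gives the homotopy to $f$.

\subsection{Proof of Proposition \ref{prop:div}}

We have $\nabla b=Dw'+D'w$. By \eqref{eq:D},
\begin{align*}
\langle Dw',u*w'+\tfrac12u\rangle&=\langle w',(I-L_w-2ww^\top)w'\rangle=1+b-2b^2,\\
\langle D'w,(L_{w'}+\tfrac12I)u\rangle&=0 .
\end{align*}
By \eqref{eq:A} and \eqref{eq:D}, $\tr(L_{w'}A)=\frac{28}{3}b-2b+\frac23b=8b$ and $\tr(L_uD')=28a-4a=24a$. Since $\tr A=32$, it follows that $\dv(u*w'+\frac12u)=8b+24a+16$. Therefore
\[
\dv W=1+17b+6b^2+24ab .
\]
Moreover, $\langle W,u\rangle=b^2+\frac12b$ and $\langle W,u'\rangle=\frac32ab$. This proves the first identity. The second follows from
\[
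\iint b=\omega^2,\qquad \iint ab=\zeta^2,\qquad \iint b^2=|Q|^2=\tfrac1{26}+\tfrac1{14}\omega^2+q^2 .
\]

\subsection{Proof of Theorem \ref{thm:J}}

Write $\epsilon=3/208$, $T=K^{-1}H^{1/2}$ and $\mathcal A=\iint\nabla W$. All integrals are with respect to $\mu_y$. Differentiating $V$ gives
\[
\nabla V=\epsilon\mathcal A\,dF+\epsilon\int v\,\psi,\qquad
v(\theta)=\int\big(W(\theta,\theta')+W(\theta',\theta)\big)\,d\mu_y(\theta').
\]
By the definition of $W$, $v=v_0+|Q|^2u$. Set $\tilde v=(32\epsilon/\sqrt{26})\,v_0$, so that $\int|\tilde v|^2=\beta^2$. Decompose $\tilde v=C\xi+v^\perp$, where the components of $v^\perp$ are orthogonal to those of $\xi$. Then $\beta^2=|C|^2+\int|v^\perp|^2$. By \eqref{eq:dF} and \eqref{eq:implicit},
\[
\nabla V=\mathcal M\,dF+\int v^\perp\Psi,\qquad
\mathcal M=\epsilon\mathcal A-\tfrac{16}{13}\epsilon|Q|^2K-CT^{-1}.
\]
Now $\tr(CH^{1/2})=32\epsilon\int\langle v_0,u\rangle$ and $\int\langle v,u\rangle=\iint\langle W,u+u'\rangle$. Proposition \ref{prop:div} therefore gives
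\[
\tr\mathcal M=-\mathcal G-\tr\big(CH^{-1/2}(K-H)\big),\qquad\text{so}\qquad
|1+\tr\mathcal M|\le|1-\mathcal G|+|C|\chi .
\]

In the exterior power $\bigwedge^{26}L^2(\mu_y)$, multilinearity of the determinant gives
\[
J=\det T\cdot\langle\Omega,\Psi_1\wedge\dots\wedge\Psi_{26}\rangle,
\]
where
\[
\Omega=(1+\tr\mathcal M)\,\xi_1\wedge\dots\wedge\xi_{26}-\sum_j\xi_1\wedge\dots\wedge(T^{-1}v^\perp)_j\wedge\dots\wedge\xi_{26},
\]
and the factor $\xi_j$ is the one replaced in the $j$th term. The 27 terms of $\Omega$ are mutually orthogonal. From the identity $KH^{-1}K=(K-H)H^{-1}(K-H)+2K-H$ we get $\|T^{-1}\|^2\le\chi^2+\frac{13}{4}\le\chi^2+20$. Hence, by Cauchy--Schwarz,
\begin{align*}
|\Omega|^2&\le\big(|1-\mathcal G|+|C|\chi\big)^2+(\chi^2+20)\int|v^\perp|^2\\
&\le\big((1-\mathcal G)^2+20\beta^2\big)\big(1+\chi^2/20\big).
\end{align*}
Since $|\Psi_1\wedge\dots\wedge\Psi_{26}|^2=\det\Gamma$, the theorem follows.

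\subsection{Proof of Theorem \ref{thm:Theta}}

We first bound the middle factor of \eqref{eq:Theta}, and then treat the cases $\ell<1/4$ and $\ell\ge1/4$ separately.

\subsubsection{The middle factor}

Let $E=Q-I/26$ and $e=|E|$. Then $e\le q+\omega/\sqrt{14}$ and $|Q|^2=\frac1{26}+e^2$. Also
\[
\int|(Q-|Q|^2I)w|^2d\mu=\tr(QE^2)-e^4\le e^2\big(\tfrac1{26}+e-e^2\big)\le\tfrac{15}{52}e^2 .
\]
Since $\|L_u\|=1$, $\|L_w+\frac12I\|=\frac32$ and $\int|Sw|^2d\mu\le r\zeta^2$, the triangle inequality gives
\[
\Big(\int|v_0|^2d\mu\Big)^{1/2}\le0.54\,q+1.5\sqrt r\,\zeta+0.65\,\omega .
\]
Put $P=0.115q^2+\frac13\zeta^2$, which is less than $0.449$ by \eqref{eq:r}. By Cauchy--Schwarz,
\[
20\beta^2\le0.164\,(4.23+6.75r)\big(P+\tfrac14\omega^2\big)\le(0.7+1.11r)\big(P+\tfrac14\omega^2\big).
\]
Next, $0\le1-\mathcal G\le1-\frac38q^2-\frac13\zeta^2$. So by \eqref{eq:r},
\[
(1-0.26q^2)^2-(1-\mathcal G)^2\ge P\big(2-0.635q^2-\tfrac13\zeta^2\big)\ge P(2-0.97r).
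\]
Subtracting, and using $2.08r-1.3=1.04(\omega-\frac14)\le1.04\,\omega^2$, we obtain
\[
(1-\mathcal G)^2+20\beta^2\le(1-0.26q^2)^2+(1.04\cdot0.449+0.4525)\,\omega^2 .
\]
The coefficient of $\omega^2$ is less than $0.92$, and $0.92\exp(0.52)<1.6$. Therefore
\begin{equation}
\label{eq:middle}
(1-\mathcal G)^2+20\beta^2\le\min\big\{1.92,\ \exp(-0.52q^2+1.6\,\omega^2)\big\}.
\end{equation}

\subsubsection{The case $\ell<1/4$}

We use the fact that elementary symmetric functions are Schur concave \citep{MOA}. Since $\chi^2=\tr(K^2H^{-1})-26$ and $K\le\frac{13}{8}I$,
\[
1+\chi^2/20\le\tfrac{169}{1280}\,\tr H^{-1}.
\]
By \eqref{eq:p}, the twelve smallest eigenvalues of $H$ have average at most $\ell$. So the spectrum of $H$ majorizes the vector with twelve entries $\ell$ and fourteen entries $m=(26-12\ell)/14$. The product $\det H\cdot\tr H^{-1}$ is the elementary symmetric function of degree 25, and thus
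\[
\det H\cdot\tr H^{-1}\le\ell^{11}m^{13}(12m+14\ell)\le23.3\,\ell^{11}m^{13}.
\]

By Ky Fan's inequality, the spectrum of $\int A\,d\mu$ is majorized by that of $A$. Its entries are also at least $\kappa=\frac{12}{13}\ell$, and $\kappa<\frac3{13}$. Comparing sums of the smallest entries shows that it is majorized by the vector consisting of $\kappa,\kappa,1-2\kappa$, fifteen ones and eight twos. Hence
\[
\det K\ge\big(\tfrac{13}{16}\big)^{26}\,2^8\,\kappa^2(1-2\kappa)\ge1.15\,\kappa^2\cdot\tfrac7{13}\ge0.52\,\ell^2 .
\]
The function $\ell^7m^{13}$ increases on $[0,\frac14]$, and at $\frac14$ it equals $4^{-7}(23/14)^{13}<0.039$. By \eqref{eq:middle},
\[
\Theta^2\le1.92\cdot\tfrac{169}{1280}\cdot23.3\cdot0.039/0.52^2<0.9 .
\]
This proves the theorem in this case.

\subsubsection{The determinant of $K$ when $\ell\ge1/4$}

Let $\phi(t)=t-1-\log t$. The function
\[
c(t)=\frac{\phi(t)}{(1-t)^2}=\int_0^1\frac{\tau\,d\tau}{1-\tau(1-t)}
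\]
is convex and decreasing for $t>0$, and
\[
c(\tfrac9{16})<0.721,\qquad c(\tfrac38)<0.911,\qquad c(\tfrac3{16})<1.305 .
\]
Put $\sigma=1-\ell\in[0,\frac34]$. The quantity $c(\frac34\ell)-\frac34$ is negative for $\sigma\le\frac14$. By convexity, it is at most $0.76\sigma-0.219$ on $[\frac14,\frac12]$ and at most $1.576\sigma-0.627$ on $[\frac12,\frac34]$. Both lines lie below $1.5\sigma^3$ for $\sigma\ge0$, because $\max_{\sigma\ge0}(\alpha\sigma-1.5\sigma^3)=\frac23\alpha\sqrt{\alpha/4.5}$ for $\alpha>0$. Therefore
\[
c(\tfrac34\ell)\le\tfrac34+1.5\sigma^3 .
\]

The eigenvalues $k_j$ of $K$ are at least $\frac34\ell\ge\frac3{16}$. Those that are at least $\frac9{16}$ satisfy $c(k_j)\le\frac34$. The others satisfy $(1-k_j)^2\le1.06(\frac{13}{16}-k_j)$, as one checks at the endpoints of $[\frac3{16},\frac9{16}]$. Since the spectrum of $\frac{16}{13}K$ is majorized by that of $A$, we have $\sum(\frac{13}{16}-k_j)_+\le\frac{13}{8}$. Using $\tr K=26$,
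\[
-\log\det K=\sum\phi(k_j)\le\tfrac34|K-I|^2+2.6\,\sigma^3 .
\]
By \eqref{eq:p} and H\"older's inequality,
\[
\sigma^3\le\Big(\sum p_i^{3/2}\Big)^2\sum(1-\lambda_i)_+^3\le\tfrac1{16}\sum(1-\lambda_i)_+^3 .
\]
We conclude that
\begin{equation}
\label{eq:detK}
-\log\det K\le\tfrac34|K-I|^2+\tfrac16\sum(1-\lambda_i)_+^3 .
\end{equation}

\subsubsection{The last factor}

For $\lambda>0$, define
\[
\eta(\lambda)=\frac{(1-\lambda)^2}{5\lambda}\quad\text{if }\lambda<1,\qquad
\eta(\lambda)=\frac{(1-\lambda)^2}{10\lambda}\quad\text{if }\lambda\ge1 .
\]
Let $Z$ be a unit vector, and put $d=|(K-I)Z|$ and $d'=|(K-\lambda I)Z|\le|1-\lambda|+d$. We claim that
\[
1+\frac{d'^2}{20\lambda}\le\big(1+\eta(\lambda)\big)\big(1+0.15\,d^2\big).
\]
There are three ranges of $\lambda$.
\begin{enumerate}
\item For $\lambda\ge1$, use $d'^2\le2(1-\lambda)^2+2d^2$.
\item For $\frac38\le\lambda<1$, use $d'^2\le4(1-\lambda)^2+\frac43d^2$ and $\lambda+\frac15(1-\lambda)^2\ge\frac49$.
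\item For $\lambda<\frac38$, use $d'\le\frac{13}{8}-\lambda\le2(1-\lambda)$.
\end{enumerate}
Since $\chi^2=\sum|(K-\lambda_iI)Z_i|^2/\lambda_i$, the claim gives
\[
\log(1+\chi^2/20)\le\sum\log\big(1+\eta(\lambda_i)\big)+0.15\,|K-I|^2 .
\]
Put $\rho(\lambda)=\frac12\big[\phi(\lambda)-\log(1+\eta(\lambda))\big]$. Combining the last inequality with \eqref{eq:middle}, \eqref{eq:detK} and $\log\det H=-\sum\phi(\lambda_i)$, we get for $\ell\ge\frac14$
\begin{equation}
\label{eq:sum}
\log\Theta\le-\sum\rho(\lambda_i)+\tfrac16\sum(1-\lambda_i)_+^3-0.26q^2+0.825|K-I|^2+0.8\,\omega^2 .
\end{equation}

\subsubsection{Reduction to one variable}

On symmetric operators, consider the self-adjoint linear map and the convex function
\[
\Lambda T=\tfrac5{16}T^L-\tfrac1{16}T,\qquad
\mathcal C(T)=0.825\,\big|\Lambda T-\tfrac{13}{24}Q^\circ\big|^2+\tfrac{14}{845}|T^L|^2 .
\]
Let $\Delta=H-I$. By \eqref{eq:K} and $|H^L|^2=\frac{338}{7}\omega^2$, the last two terms of \eqref{eq:sum} add up to $\mathcal C(\Delta)$. By \eqref{eq:ell}, $\omega\le\frac{10}{13}$ and $I-K\le\frac{13}{16}I$. Hence the gradient of $\mathcal C$ at $\Delta$ satisfies
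\[
\nabla\mathcal C(\Delta)=\Big(1.65\cdot\tfrac{65}{448}+\tfrac4{65}\Big)L_{\bar w}+\tfrac{1.65}{16}(I-K)\le0.32\,I .
\]
Write $\Delta=\Delta_1+\Delta_2$, where $\Delta_2=(H-3I)_+$. By convexity,
\[
\mathcal C(\Delta)\le\mathcal C(\Delta_1)+0.32\,\tr\Delta_2 .
\]
For any symmetric $T$, since $Q^\circ$ is orthogonal to $T^L$,
\[
\big|\Lambda T-\tfrac{13}{24}Q^\circ\big|^2\le\tfrac1{16}|T^L|^2+\big(\tfrac1{16}|T-T^L|+\tfrac{13}{24}q\big)^2\le\tfrac1{16}|T|^2+\tfrac{169}{540}q^2 .
\]
So $\mathcal C(\Delta_1)\le0.069|\Delta_1|^2+0.259q^2$. We now show that, for all $\lambda>0$,
\begin{equation}
\label{eq:scalar}
\rho(\lambda)\ge0.07\big(\min(\lambda,3)-1\big)^2+0.32(\lambda-3)_++\tfrac16(1-\lambda)_+^3 .
\end{equation}

For $\lambda=1-t$ with $0<t<1$, we have $2\rho=-t-\log(1-t+t^2/5)$. The quadratic factors as $(1-\alpha_1t)(1-\alpha_2t)$ with $\alpha_1,\alpha_2\in(0,1)$, so all Taylor coefficients of $\rho$ are nonnegative. Keeping three terms,
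\[
\rho\ge0.15t^2+\tfrac1{15}t^3+0.035t^4 .
\]
Thus \eqref{eq:scalar} follows from $0.08-0.1t+0.035t^2>0$, which holds because the discriminant is negative.

For $\lambda\ge1$, we have $(1-\lambda)^2/\lambda\le2\phi(\lambda)$, so $\rho\ge0.4\,\phi$. On $[1,3]$, this gives \eqref{eq:scalar} because $0.4\,c(3)>0.09$. For $\lambda\ge3$, the tangent line at $\lambda=5$ gives
\[
0.4\,\phi(\lambda)\ge0.956+0.32(\lambda-5)\ge0.28+0.32(\lambda-3).
\]
This proves \eqref{eq:scalar}.

Substituting into \eqref{eq:sum} gives $\log\Theta\le-0.001(|\Delta_1|^2+q^2)$. Either $\Delta_1=\Delta$ or $|\Delta_1|^2\ge4$, and in both cases the theorem follows.

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:sph}}

\subsubsection{The inequalities}

By \eqref{eq:degree} and Theorems \ref{thm:J} and \ref{thm:Theta}, every equivariant $\Phi$ satisfies
\begin{equation}
\label{eq:chain}
|\deg f|\,\Vol(M,g_0)\le\int_N\Theta\,(\det\Gamma)^{1/2}\le\Big(\frac{13}{128}\Big)^{13}\int_N(\det g_\Phi)^{1/2}.
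\end{equation}
For $s>h(g)$, let $\Phi^s_y$ be the function $z\mapsto e^{-s\,{\rm dist}(y,z)/2}$, normalized in $L^2(\tilde N)$. The distance is 1-Lipschitz in $y$, and it is smooth near $y$ for almost every $z$. Dominated convergence shows that $\Phi^s$ is $C^1$. Normalization only removes the radial part of the derivative, so
\begin{equation}
\label{eq:trace}
\tr g_{\Phi^s}\le s^2/4,\qquad \tr\Gamma\le26\,(s/32)^2 .
\end{equation}
By the arithmetic--geometric mean inequality, the right side of \eqref{eq:chain} is at most $(s/32)^{26}\Vol(N,g)$. Letting $s\downarrow h(g)$ proves the inequality in Theorem \ref{thm:main}.

Now take $(N,g)=(M,g_0)$ and let $f$ be the identity. Then \eqref{eq:chain} is the lower bound in Corollary \ref{cor:sph}. The maps $\Phi^s$ with $s\downarrow32$ give the upper bound.

\subsubsection{The equality case}

A homothetic covering clearly gives equality. Conversely, assume equality, and scale $g$ so that $h(g)=32$ and $\Vol(N,g)=|\deg f|\,\Vol(M,g_0)$. We follow the limiting argument of \citet{BCG95}. Attach a subscript $s$ to the objects defined by $\Phi^s$, and let $s\downarrow32$ with $s\le33$.

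By \eqref{eq:chain} and \eqref{eq:trace}, both $\Theta_s$ and $\det\Gamma_s$ tend to one in measure. Theorem \ref{thm:Theta} implies that $\delta_s\to0$ in measure. The trace bound \eqref{eq:trace} implies that $\Gamma_s\to I$ in measure. By \eqref{eq:dF} and Bessel's inequality,
\begin{equation}
\label{eq:lip}
\|dF_s\|\le\|K_s^{-1}H_s^{1/2}\|\;\|\Gamma_s\|^{1/2}.
\end{equation}

On the set where $\delta_s\le1$, equation \eqref{eq:K} gives $\|K_s-I\|\le\frac14+\frac{13}{24}<1$, so $dF_s$ is bounded there independently of $s$. The covariant derivatives of $H_s$ and $Q_s$ are bounded in terms of $\|dF_s\|$ and $\tr\Gamma_s$. Hence the functions $\min(\delta_s,1)$ are uniformly Lipschitz on $N$. They tend to zero in measure, and therefore uniformly. Thus $H_s\to I$ and $K_s\to I$ uniformly.

By \eqref{eq:lip}, the maps $F_s:N\to M$ are now uniformly Lipschitz for $s$ near 32, and $(\|dF_s\|-1)_+\to0$ in $L^1$. A subsequence converges uniformly to a map $F_\infty$ homotopic to $f$. Weak lower semicontinuity gives $\|dF_\infty\|\le1$ almost everywhere, so $F_\infty$ is 1-Lipschitz.

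Finally, we apply Proposition C.1 of \citet{BCG95}: a 1-Lipschitz map $F$ between closed connected oriented Riemannian manifolds $N$ and $M$ of the same dimension, with $\Vol(N)=|\deg F|\,\Vol(M)$, is a Riemannian covering. This completes the proof.

%========================================================================
\end{document}
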